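\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)},ref=\roman*}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\cA{\mathcal{A}} \def\cD{\mathcal{D}} \def\cG{\mathcal{G}}
\def\cN{\mathcal{N}} \def\cO{\mathcal{O}} \def\cT{\mathcal{T}}
\def\cU{\mathcal{U}} \def\cW{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\PH}{PH}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{teoD}{Theorem D}
\newtheorem*{corE}{Corollary E}
\newtheorem{teo}{Theorem}[section]
\newtheorem{quest}{Question}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{af}{Claim}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}

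\title[Robust transitivity in the $C^r$-topology]{Robust transitivity \emph{versus} trapping regions\\ in the $C^r$-topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider partially hyperbolic diffeomorphisms whose center bundle is one-dimensional and has an invariant orientation. For every $2\le r\le\infty$, we prove that each of them is $C^r$-approximated either by diffeomorphisms with a trapping region or by $C^1$-robustly transitive diffeomorphisms whose two strong foliations are minimal. In the volume-preserving class the second alternative always holds. Under the orientation assumption, this answers a question of Crovisier and Potrie, who treated $r=1$. Without that assumption, we prove that quasi-attractors are finite in number on a $C^1$-open and $C^r$-dense set.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is \emph{transitive} if one of its forward orbits is dense. This fails when $f$ has a \emph{trapping region}, that is, an open set $\emptyset\ne U\ne M$ with $f(\overline U)\subset U$. Bonatti and Crovisier \cite{BC1} showed that for $C^1$-generic diffeomorphisms there is no other obstruction. One would like to know when transitivity is moreover robust, and whether the alternative survives in finer topologies.

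Let $\PH^r_{c=1}(M)$ be the space of $C^r$-diffeomorphisms with a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded and $\dim E^c=1$. Crovisier and Potrie \cite{CP} recently proved the following.
\medskip

\noindent{\bf $C^1$-dichotomy.} \emph{The diffeomorphisms which are robustly transitive or have a trapping region are dense in $\PH^1_{c=1}(M)$.}
\medskip

They asked whether their results hold in the $C^r$-topology \cite[Question 1]{CP}. Their proof needs $C^1$-perturbations to connect pseudo-orbits, to break joint integrability, to make certain invariant sets hyperbolic and to create blenders.

We answer the question in the subset $\PH^r_+(M)\subset\PH^r_{c=1}(M)$ of diffeomorphisms which preserve an orientation of $E^c$. This subset is open and closed. Every element of $\PH^r_{c=1}(M)$ satisfies the condition after passing, if necessary, to a double cover and to the second iterate. We do not assume dynamical coherence.

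\begin{teoA}
For every $2\le r\le\infty$, there is a $C^1$-open and $C^r$-dense subset of $\PH^r_+(M)$ whose elements either are $C^1$-robustly transitive or have a trapping region.
\end{teoA}

Here \emph{$C^1$-robustly transitive} means that a whole neighborhood in $\mathrm{Diff}^1(M)$ consists of transitive diffeomorphisms. We add the subscript $\vol$ to denote the diffeomorphisms which preserve a given smooth volume.

\begin{teoB}
For every $2\le r\le\infty$, the $C^1$-robustly transitive diffeomorphisms are $C^r$-dense in $\PH^r_{+,\vol}(M)$.
\end{teoB}

Both theorems follow from a statement on the strong foliations $\cW^s,\cW^u$, tangent to $E^s,E^u$. A foliation is \emph{minimal} if all its leaves are dense.

\begin{teoC}
There are disjoint open sets $\cO_m,\cO_a\subset\PH^1_+(M)$ such that:
\begin{itemize}
\item Every $f\in\cO_m$ has a minimal strong foliation, hence is topologically mixing. If $f$ is $C^2$, both $\cW^s$ and $\cW^u$ are minimal.
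\item Every $f\in\cO_a$ has finitely many minimal $\cW^u$-saturated compact sets, and each lies in a connected component of a proper quasi-attractor. This is also true of $f^{-1}$.
\end{itemize}
For every $2\le r\le\infty$, the set $\cO_m\cup\cO_a$ contains a $C^r$-dense subset of $\PH^r_+(M)$, and $\cO_m$ contains a $C^r$-dense subset of $\PH^r_{+,\vol}(M)$.
\end{teoC}

\begin{obs}
The proof also shows that, for $C^r$-generic $f\in\PH^r_+(M)$, the minimal $\cW^u$-saturated compact sets are exactly the connected components of the quasi-attractors.
\end{obs}

The closest earlier result in the $C^r$-topology is due to Shi and Wang \cite{SW}, who built on the closing lemma of Gan and Shi \cite{GS}. Among the elements of $\PH^r_+(M)$ which are dynamically coherent and plaque expansive, they showed that a generic one is transitive or has a trapping region. This gives neither robustness nor minimality. In the conservative case, Yang \cite{Y} proved $C^1$-robust transitivity for accessible $C^2$-diffeomorphisms with non-zero center exponent; the $C^r$-density of the latter condition is posed as a problem in \cite{GS}. Kleptsyn, Kudryashov and Okunev \cite{KKO} obtained an analogue of Theorem A for semigroups of orientation-preserving circle diffeomorphisms.

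One step of our proof needs no orientation. It extends to every $r$ the $C^1$-theorem of Crovisier, Potrie and Sambarino \cite{CPS}.

\begin{teoD}
For every $2\le r\le\infty$, there is a $C^1$-open and $C^r$-dense subset of $\PH^r_{c=1}(M)$ whose elements have finitely many minimal $\cW^u$-saturated compact sets, hence finitely many quasi-attractors.
\end{teoD}

Combined with the work of Avila, Crovisier and Wilkinson, the same step gives the next statement. They announced it for all $r>1$ in \cite[Theorem A]{ACW}, where openness is proved and density is deferred to a later version.

\begin{corE}
For every $2\le r\le\infty$, both strong foliations are minimal on a $C^1$-open and $C^r$-dense subset of the transitive Anosov diffeomorphisms in $\PH^r_{c=1}(M)$.
\end{corE}

\subsection{Techniques and some questions}

As in \cite{CP}, we study minimal $\cW^u$-saturated sets and obtain robustness from the SH property of \cite{PS} and from \cite{ACW}. From \cite{CP} we use only results that involve no perturbation. There are four further ingredients.

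The first is a connecting lemma for pseudo-orbits. It uses the monotone perturbations of \cite{GS,SW}, but is proved by a continuation argument which needs no center foliation. The second is a random perturbation which destroys joint integrability at all pairs of points at once. It is supported in a region with large return time, as in \cite{CPS}, and the counting is in the spirit of Moreira and Yoccoz \cite{MY}. (A probabilistic approach to Corollary E is also announced in \cite{ACW}.)

The third is a rigidity statement. On a transverse lamination with no center-contracting periodic point, the SH property can only fail if the center derivative is bounded above and below. That case is handled by a Denjoy--Schwartz argument \cite{Sc} on the section constructed in \cite{CP}. In this way we never have to make an invariant set hyperbolic by perturbation. The fourth derives the SH property from a heterodimensional cycle whose center multipliers are multiplicatively independent, a condition which Li and Turaev \cite{LT} used to produce blenders.

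Our proof of the connecting lemma depends on the orientation, and we have not been able to remove it.

\begin{quest}
Do Theorems A, B and C hold when $E^c$ has no invariant orientation?
\end{quest}

\subsection*{Organization of the paper}
Notation is fixed in \S\ref{s.prelim} and the connecting lemma is proved in \S\ref{s.connect}. In \S\ref{s.NJI} and \S\ref{s.SH} we discuss joint integrability and the SH property, and state three results whose proofs are postponed. The main theorems are deduced in \S\ref{s.main}. The postponed proofs occupy \S\ref{s.break}, \S\ref{s.neutral} and \S\ref{s.cycle}.

\section{Preliminaries}\label{s.prelim}

We fix $2\le r\le\infty$. The letter $\cD$ denotes either $\PH^r_{c=1}(M)$ or $\PH^r_{c=1,\vol}(M)$, with the $C^r$-topology, and $\cD_+=\cD\cap\PH^r_+(M)$. A property is \emph{generic} if it holds on a dense $G_\delta$ subset. The letters $c,C$ denote positive constants which may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

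\subsection{Partially hyperbolic notations}

We use a smooth adapted metric \cite{Go} for which the three bundles are almost orthogonal. Thus some $\lambda<1$ is larger, at every point, than
\[
\|Df|_{E^s}\|,\quad \|(Df|_{E^u})^{-1}\|,\quad \|Df|_{E^s}\|/\|Df|_{E^c}\|,\quad \|Df|_{E^c}\|\,\|(Df|_{E^u})^{-1}\|.
\]
We fix thin invariant cone fields and a small $r_0>0$ such that $Df$ and the splitting are almost constant on balls of radius $100r_0$. These choices remain valid on a $C^1$-neighborhood of $f$.

For $\bullet=s,u$, let $\cW^\bullet_\rho(x)$ be the closed ball of radius $\rho$ in the leaf of $x$, and $\cW^\bullet_{loc}(x)=\cW^\bullet_{10r_0}(x)$. An \emph{unstable disk} is a set $\cW^u_\rho(x)$ with $\rho>0$. A \emph{center arc} is a $C^1$-arc $J$ tangent to $E^c$, and $|J|$ is its length. By Peano's theorem, center arcs exist through every point.

We set $\phi=\log\|Df|_{E^c}\|$ and $S_n\phi=\sum_{i=0}^{n-1}\phi\circ f^i$. When $f$ is $C^2$, the function $\phi$ is H\"older. The oscillation of $S_n\phi$ on the sets $\cW^s_1(x)$ and $f^{-n}(\cW^u_1(x))$ is then bounded independently of $x$ and $n$.

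A periodic point $p$ is \emph{center-contracting} (resp.\ \emph{center-expanding}) if its center exponent is negative (resp.\ positive). Its full invariant manifolds are denoted by $W^s(p),W^u(p)$. Generically in $\cD$, all periodic points are hyperbolic (by the Kupka--Smale theorem and \cite{R}), and at least one exists \cite[Theorems A and B]{GS}.

\subsection{Unstable laminations and quasi-attractors}

An \emph{unstable lamination} is a non-empty compact $\cW^u$-saturated set. It is \emph{minimal} if it is so for the inclusion, and \emph{$f$-minimal} if it is invariant and minimal among the invariant ones. In an $f$-minimal lamination $\Lambda$, the forward iterates of any unstable disk contain disks $\cW^u_1(x)$ with $x$ arbitrarily close to any given point of $\Lambda$. In particular $f|_\Lambda$ is transitive.

The \emph{basin} of $\Lambda$ is $\{x:\omega(x)\subset\Lambda\}$. A set is \emph{$\eps$-dense on} $\Lambda$ if it meets every open $\eps$-ball centered in $\Lambda$. We shall use the following fact from \cite[\S 8]{ABC} and the proof of \cite[Proposition 7.1]{CP}.

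\begin{lema}\label{l.negative}
If an invariant unstable lamination carries an ergodic measure with negative center exponent, then it contains a center-contracting periodic point.
\end{lema}

We write $x\dashv y$ if there are $\delta$-pseudo-orbits from $x$ to $y$ for all $\delta>0$. A non-empty compact invariant set $Q$ is a \emph{quasi-attractor} if $Q=\{y:x\dashv y\}$ for each $x\in Q$. It is \emph{proper} if $Q\neq M$. Quasi-attractors are pairwise disjoint unstable laminations. Every trapping region contains one, and a proper one has a basis of neighborhoods which are trapping regions.

\section{Connecting pseudo-orbits}\label{s.connect}

Let $f\in\PH^1_+(M)$. A vector is \emph{positive} if its component along $E^c$, parallel to $E^s\oplus E^u$, is positive. Smooth positive vector fields always exist.

In the conservative case we need the next lemma (compare \cite[\S 6]{GS}). Recall that $f$ is \emph{accessible} if $M$ is the only non-empty set saturated by both strong foliations. This holds on an open and dense subset of $\PH^r_{c=1,\vol}(M)$ by \cite{HHU}.

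\begin{lema}\label{l.divfree}
If $f$ is accessible, there is a smooth positive vector field with zero divergence.
\end{lema}

\begin{proof}
Fix $x\in M$. Let $A$ be the set of endpoints of piecewise $C^1$ paths from $x$ with positive velocity. It is open and non-empty. Let $y\in A$ and $y'\in\cW^s(y)$, and take a short positive center arc $J\subset A$ ending at $y$. By domination, $d(f^ny,f^ny')=o(\min\{1,|f^nJ|\})$. For large $n$ we can therefore modify the end of $f^nJ$ to get a positive path ending at $f^ny'$. Pulling back gives $y'\in A$. The same argument applies to $\cW^u$, so $A=M$.

Hence every point lies on a positive loop, which can be made smooth and embedded. A thin tube around it supports a divergence-free field which is non-zero on the loop and positive wherever it is non-zero. A finite sum of such fields is positive everywhere.
\end{proof}

\begin{teo}\label{t.connect}
Let $f\in\PH^1_+(M)$, let $(X_t)$ be the flow of a smooth positive vector field $X$, and set $f_t=X_t\circ f$. If $x\dashv y$, then for every $\eps>0$ there are $|t|<\eps$, $z\in B_\eps(x)$ and $N\ge1$ such that $f_t^N(z)\in B_\eps(y)$.

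If $x$ is a center-contracting periodic point, one can require that $z$ lie in the strong unstable leaf of its continuation. If $y$ is a center-expanding periodic point, one can require that $f_t^N(z)$ lie in the strong stable leaf of its continuation. The two requirements can be met simultaneously.
\end{teo}

\begin{proof}
Let $x=x_0,\dots,x_N=y$ be a $\delta$-pseudo-orbit, with $\delta$ small. The constants below depend neither on $\delta$ nor on $N$. Choose smooth vector fields $Z_n$, of $C^1$-norm at most $C\delta$, whose time-one maps send $f(x_{n-1})$ to $x_n$. For $s\in[0,1]$ and small $t$, put
\[
f_n^{s,t}=X_t\circ(Z_n)_{1-s}\circ f,\qquad y_n=f_n^{s,t}(y_{n-1}).
\]
Call $(s,t,y_0)$ a \emph{solution} if $y_0\in\cW^u_{loc}(x_0)$ and $y_N\in\cW^s_{loc}(x_N)$. We will continue the solution $(0,0,x_0)$ up to $s=1$.
\smallskip

\emph{The linearized problem.} Along a solution, let $A_n=Df_n^{s,t}(y_{n-1})$. Use these maps to push $E^u$ and $E^c\oplus E^u$ forward from $y_0$, and to pull $E^s$ and $E^s\oplus E^c$ back from $y_N$. All the maps $f_n^{s,t}$ are $C^1$-close to $f$. By cone invariance we thus get a splitting $T_{y_n}M=F^s_n\oplus F^c_n\oplus F^u_n$ which is invariant under the $A_n$ and uniformly close to the splitting of $f$. In particular the $A_n$ preserve the orientation of $F^c$, and the component $X^c_n$ of $X(y_n)$ along $F^c_n$ is at least $c>0$.

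A variation $(\dot s,\dot t,v_0)$ of the solution satisfies
\[
v_n=A_nv_{n-1}+\dot t\,X(y_n)+\dot s\,W_n,\qquad v_0\in F_0^u,\quad v_N\in F^s_N,
\]
where $\|W_n\|\le C\delta$. Since $v^c_0=v^c_N=0$, the center component gives
\[
\sum_{n=1}^N\kappa_n\,(\dot t\,X_n^c+\dot s\,W_n^c)=0,\qquad\text{where }\ \kappa_n=\|A_N\cdots A_{n+1}|_{F^c_n}\|>0 .
\]
Hence $|\dot t|\le C\delta|\dot s|$. Now solve the stable component forward from $v_0^s=0$, and the unstable one backward from $v_N^u=0$. Summing geometric series gives $\|v_n^s\|+\|v_n^u\|\le C\delta|\dot s|$ for all $n$. In particular $\|v_0\|+\|v_N\|\le C\delta|\dot s|$.
\smallskip

\emph{Continuation.} For fixed $s$ there are $1+\dim E^u$ unknowns $(t,y_0)$ and as many equations. The estimates with $\dot s=0$ show that the linearized system is invertible. By the implicit function theorem the solution can be continued in $s$, and $t$, $y_0$, $y_N$ move with speed at most $C\delta$. They stay in the interior of their domains, so the continuation reaches $s=1$. There all the maps are equal to $f_t$, and the first assertion follows.
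\smallskip

\emph{Periodic endpoints.} If $x$ is center-contracting, add $k$ turns along its orbit at the beginning of the pseudo-orbit. While the corresponding points $y_n$ stay near that orbit, $F^c$ is exponentially contracted along this initial segment. As $v_0^c=0$, the bound $C\delta|\dot s|$ then holds there for $\|v_n^c\|$ too. So these points never move by more than $C\delta$, with $C$ independent of $k$. If $y$ is center-expanding, add $k$ turns at the end and argue symmetrically.

Let $k\to\infty$ along a subsequence. In the limit we get an orbit of some $f_t$, with $|t|\le C\delta$, whose whole past stays $C\delta$-close to the orbit of $x$ (resp.\ whose future stays $C\delta$-close to the orbit of $y$). It lies in the unstable (resp.\ stable) manifold of the continuation, which is a strong leaf.
\end{proof}

We deduce a $C^r$-counterpart of \cite[Proposition 2.6]{CP}.

\begin{cor}\label{c.QA}
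Let $f$ be generic in $\cD_+$ and let $\Lambda$ be an $f$-minimal unstable lamination. If $\Lambda$ contains a center-contracting periodic point, or if its basin has non-empty interior, then it is a quasi-attractor.
\end{cor}

\begin{proof}
Consider the maps $g\mapsto\overline{\bigcup_{n\ge0}g^n(B)}$, for $B$ in a countable basis of open sets. Consider also the locally defined maps $g\mapsto\overline{\bigcup_ng^n(\cW^u_g(p_g))}$, for $p$ center-contracting. They are lower semi-continuous, so a generic $f$ is a continuity point of all of them. By Lemma \ref{l.divfree}, we may also assume that the family $(f_t)$ lies in $\cD_+$. Since $f|_\Lambda$ is transitive, it remains to exclude that $x\dashv y$ for the points $x\in\Lambda$ and some $y\notin\Lambda$.

If $\Lambda$ contains a center-contracting point $p$, then Theorem \ref{t.connect} and continuity give $y\in\overline{\bigcup_nf^n(\cW^u(p))}=\Lambda$, a contradiction.

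In the other case, let $V$ be a closed neighborhood of $\Lambda$ with $y\notin V$. By Baire's theorem, the basin contains a basic open set $B$ whose forward iterates all lie in $V$. The points $x\in B$ satisfy $x\dashv y$. Theorem \ref{t.connect} and continuity give $y\in\overline{\bigcup_{n\ge0}f^n(B)}\subset V$, again a contradiction.
\end{proof}

\section{Joint integrability and transversality}\label{s.NJI}

No orientation is assumed in this section.

\subsection{Definitions}

We say that $f$ is \emph{strongly non-jointly integrable} if, for all $x\ne y$ in the same stable leaf, the stable holonomy from $x$ to $y$ sends no neighborhood of $x$ in $\cW^u(x)$ into $\cW^u_{loc}(y)$. Every unstable lamination of $f$ then satisfies \cite[Definition 4.1]{CP}.

Choose, locally, a smooth unit vector field $X$ close to $E^c$. For $d(x,y)\le3r_0$, let $\Delta(x,y)$ be the unique small $t$ such that $X_t(\cW^s_{loc}(y))$ meets $\cW^u_{loc}(x)$. This number is continuous in $(x,y,f)$ and vanishes exactly when the two plaques meet. Its sign tells on which side of $\cW^u_{loc}(x)$ the stable plaque passes.

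An \emph{$\eps$-crossing} is a pair $(x,y)$, with $y\in\cW^s_{r_0}(x)$, such that $\Delta(y,\cdot)$ takes both signs on $\cW^u_\eps(x)$. The intermediate value theorem gives:
\begin{equation}\label{e.cross}
\parbox{0.85\textwidth}{if $(x,y)$ is a crossing and $(x',y',g)$ is close to $(x,y,f)$, then a local stable leaf of $g$ meets both $\cW^u_{g,loc}(x')$ and $\cW^u_{g,loc}(y')$.}
\end{equation}
An unstable lamination is \emph{transverse} \cite[Definition 4.2]{CP} if, for each small $\eps$, all its sufficiently large unstable disks contain an $\eps$-crossing.

\begin{teo}[Crovisier--Potrie]\label{t.CP}
Let $f\in\cD$ be strongly non-jointly integrable and let $\Lambda$ be an $f$-minimal unstable lamination.
\begin{enumerate}
\item $\Lambda$ is a finite union of minimal unstable laminations.
\item If $\Lambda=M$, or if $\Lambda$ has no center-contracting periodic point, then $\Lambda$ is transverse.
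\item If the basin of $\Lambda$ has empty interior, then $\Lambda$ contains a non-empty totally disconnected compact set $K$ which is invariant under an iterate of $f$ and meets each unstable leaf at most once.
\end{enumerate}
\end{teo}

Item (i) is \cite[Remark 4.5 and \S7.3]{CP}, and (ii) is \cite[Propositions 7.1 and 7.2]{CP}. In (iii), $\Lambda$ is transversally totally disconnected by \cite[Proposition 4.9]{CP}, and $K$ is given by \cite[Proposition 8.1]{CP}. It is totally disconnected because it locally embeds in a transverse section of $\Lambda$.

The next result will be proved in \S\ref{s.break}.

\begin{teo}\label{t.NJI}
A generic $f\in\cD$ is strongly non-jointly integrable.
\end{teo}

\subsection{Finiteness}

The following is a variant of the argument of \cite{CPS}.

\begin{prop}\label{p.finite}
If $f\in\cD$ is strongly non-jointly integrable, it has a finite number $k$ of minimal unstable laminations. Every $g$ that is $C^1$-close to $f$ has at most $k$.
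\end{prop}

\begin{proof}
Call a minimal unstable lamination \emph{basic} if it lies in an $f$-minimal one. By Theorem \ref{t.CP}, a basic lamination $\Lambda$ is periodic and contains a center-contracting periodic point $p$ or a crossing. So there is $\eps_\Lambda>0$ such that, for $g$ close to $f$:
\begin{equation}\label{e.meet}
\parbox{0.85\textwidth}{two unstable laminations $L,L'$ of $g$ intersect if $g^{-n}L$ and $g^{-n}L'$ are both $\eps_\Lambda$-dense on $\Lambda$ for infinitely many $n\ge0$.}
\end{equation}
Indeed, these two iterates both meet $W^s_{loc}(p_g)$, or they meet a common local stable leaf by \eqref{e.cross}. Applying $g^n$ gives $d(L,L')=0$.

Let $L$ be any minimal unstable lamination of $f$. Its backward iterates accumulate on an invariant unstable lamination, hence on a point of a basic lamination $\Lambda$. As $\Lambda$ is minimal, $f^{-n}L$ is $\eps_\Lambda$-dense on $\Lambda$ for infinitely many $n$. We can take these $n$ congruent modulo the period of $\Lambda$. By \eqref{e.meet}, $L$ meets an iterate of $\Lambda$, so $L$ is basic.

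Thus the closure of every unstable leaf contains a basic lamination. By compactness, there are $R>0$ and distinct basic laminations $\Lambda_1,\dots,\Lambda_k$ such that each disk $\cW^u_R(x)$ is $\eps_{\Lambda_i}$-dense on some $\Lambda_i$. This persists for $g$ close to $f$. By the pigeonhole principle and \eqref{e.meet}, among any $k+1$ unstable laminations of $g$, two intersect. So $g$ has at most $k$ minimal ones, and $f$ has exactly $k$.
\end{proof}

\section{The SH property}\label{s.SH}

\subsection{Definition and robust minimality}

An invariant unstable lamination $\Lambda$ has the \emph{SH property} if there are $c,C>0$ such that every disk $\cW^u_1(x)\subset\Lambda$ contains a point $y$ with
\begin{equation}\label{e.SH}
S_n\phi(f^ky)\ge cn-C\qquad\text{for all }k,n\ge0 .
\end{equation}

\begin{teo}\label{t.known}
Let $\Lambda$ be an invariant unstable lamination of $f\in\cD$ with the SH property.
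\begin{enumerate}
\item {\upshape(Pujals--Sambarino)} If $\Lambda=M$ and $\cW^s$ is minimal, then $\cW^s_g$ is minimal for every $g$ that is $C^1$-close to $f$.
\item {\upshape(Avila--Crovisier--Wilkinson)} If $\Lambda$ is transverse and $g$ is a $C^2$-diffeomorphism $C^1$-close to $f$, then every $g$-invariant unstable lamination in a small neighborhood of $\Lambda$ contains a disk tangent to $E^c_g\oplus E^u_g$. In particular its basin has non-empty interior.
\end{enumerate}
\end{teo}

Item (i) is the main result of \cite{PS}. Item (ii) is \cite[Theorem C]{ACW}, together with the $C^1$-robustness of its hypotheses, proved in the same paper; see also \cite[Theorem 5.3]{CP}.

\begin{cor}\label{c.robust}
Let $f\in\cD$ be strongly non-jointly integrable. Assume that both strong foliations are minimal and that $M$ has the SH property. Then, for every $g$ that is $C^1$-close to $f$, the foliation $\cW^s_g$ is minimal, and so is $\cW^u_g$ if $g$ is $C^2$.
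\end{cor}

\begin{proof}
By Theorem \ref{t.known}(i), $\cW^s_g$ is minimal, so $g$ is transitive. By Proposition \ref{p.finite}, $g$ has a unique minimal unstable lamination $L$, which is therefore invariant. If $g$ is $C^2$, Theorems \ref{t.CP}(ii) and \ref{t.known}(ii) show that the basin of $L$ has non-empty interior. It then contains a point with dense forward orbit, so $L=M$.
\end{proof}

\subsection{A trichotomy}

\begin{lema}\label{l.select}
Let $\Lambda$ be an invariant unstable lamination and $\psi$ a H\"older function. Assume that $\sup\{S_n\psi(y):n\ge0,\ y\in D\}=+\infty$ for every unstable disk $D\subset\Lambda$. Then there are $c,C>0$ such that every disk $\cW^u_1(x)\subset\Lambda$ contains a point satisfying \eqref{e.SH} with $\psi$ in place of $\phi$.
\end{lema}

\begin{proof}
Given $x\in\Lambda$, choose $y\in\cW^u_{1/2}(x)$ and $n$ with $S_n\psi(y)$ very large. Then $n$ is large, so $f^{-n}(\cW^u_1(f^ny))$ lies in the interior of $\cW^u_1(x)$. By bounded oscillation, $S_n\psi>1$ on this set. These conditions are open, so by compactness $n$ can be bounded independently of $x$. Repeat the construction from $f^ny$, and so on. The resulting nested disks intersect in the required point.
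\end{proof}

We say that $\Lambda$ is \emph{neutral} if $\sup\{|S_n\phi(x)|:n\ge0,\ x\in\Lambda\}<\infty$.

\begin{prop}\label{p.tricho}
Let $f\in\cD$. A transverse $f$-minimal unstable lamination $\Lambda$ has the SH property, or contains a center-contracting periodic point, or is neutral.
\end{prop}

\begin{proof}
Assume that the first two cases fail. By Lemma \ref{l.select} for $\phi$, there is an unstable disk $D\subset\Lambda$ on which $S_n\phi\le C$ for all $n$. By Lemma \ref{l.negative}, and Lemma \ref{l.select} for $-\phi$, there is an unstable disk $D'\subset\Lambda$ on which $S_n\phi\ge-C$ for all $n$.

Both properties pass to forward iterates, with another constant. Since $\Lambda$ is $f$-minimal and contains a crossing, \eqref{e.cross} allows us to assume that some interior points $w\in D$ and $w'\in D'$ lie in the same local stable leaf. Then $S_m\phi(w)-S_m\phi(w')$ is bounded. So both sums are bounded above \emph{and} below.

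For large $m$ and $v\in\cW^u_1(f^mw)$ we have $f^{-m}v\in D$. Hence, for all $n\geq 0$,
\[
S_n\phi(v)=S_{n+m}\phi(f^{-m}v)-S_m\phi(f^{-m}v)\le C,
\]
with $C$ independent of $m$. Likewise $S_n\phi\ge-C$ on $\cW^u_1(f^mw')$. Along a subsequence, these two disks converge to the same unstable disk $D_\infty$, and $|S_n\phi|\le C$ on $D_\infty$. The forward orbit of $D_\infty$ is dense in $\Lambda$, so $|S_n\phi|\le2C$ on $\Lambda$.
\end{proof}

The next two propositions deal with the last two cases. They will be proved in \S\ref{s.neutral} and \S\ref{s.cycle}.

\begin{prop}\label{p.neutral}
Let $f\in\cD_+$ be strongly non-jointly integrable. If an $f$-minimal unstable lamination is neutral and has no periodic point, then its basin has non-empty interior.
\end{prop}

\begin{prop}\label{p.cycle}
Let $f\in\cD_+$, and assume that $f$ is accessible in the conservative case. Suppose that both strong foliations are minimal and that $f$ has a center-contracting and a center-expanding periodic point. Then $f$ is a limit in $\cD_+$ of diffeomorphisms for which $M$ has the SH property.
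\end{prop}

\section{Proof of the main results}\label{s.main}

\subsection{Proof of Theorem D and Corollary E}

Theorem D follows from Theorem \ref{t.NJI} and Proposition \ref{p.finite}.

For Corollary E, take a generic transitive Anosov diffeomorphism $f$. Up to replacing $f$ by $f^{-1}$, the center is expanded. Then $\cW^s$ is minimal and every invariant unstable lamination has the SH property. By Theorems \ref{t.NJI}, \ref{t.CP}(ii) and \ref{t.known}(ii), the basin of any $f$-minimal lamination has non-empty interior. By transitivity this lamination is $M$. As $M$ is connected, Theorem \ref{t.CP}(i) shows that $\cW^u$ is minimal. We conclude by Corollary \ref{c.robust}. \qed

\subsection{Proof of Theorems A, B and C}

It is enough to prove Theorem C. Let $\cO_m$ and $\cO_a$ be the interiors, in $\PH^1_+(M)$, of the sets of diffeomorphisms satisfying its first and second item. They are disjoint.

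Let $\cG\subset\cD_+$ be a dense $G_\delta$ subset, invariant under $f\mapsto f^{-1}$, on which Corollary \ref{c.QA} and Theorem \ref{t.NJI} hold. We also require that its elements have periodic points, all hyperbolic, and that they be accessible in the conservative case.

\begin{af}
For $f\in\cG$, every $f$-minimal unstable lamination $\Lambda$ is a quasi-attractor.
\end{af}

\begin{proof}
By Corollary \ref{c.QA}, we may assume that $\Lambda$ has no center-contracting periodic point, and we must show that its basin has non-empty interior. By Theorem \ref{t.CP}(ii), $\Lambda$ is transverse. By Proposition \ref{p.tricho}, it has the SH property or is neutral. In the first case Theorem \ref{t.known}(ii) applies. In the second, $\Lambda$ has no periodic point, because these are hyperbolic, and Proposition \ref{p.neutral} applies.
\end{proof}

Let $\cA\subset\cD_+$ be the open set of diffeomorphisms with a trapping region; it is empty in the conservative case. Put $\cT=\cD_+\setminus\overline\cA$. Since $\cA\cup\cT$ is open and dense, it suffices to consider the following two cases.
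\medskip

\noindent{\bf First case: $f\in\cG\cap\cA$.}
By Proposition \ref{p.finite}, $f$ has finitely many minimal unstable laminations $\Lambda_1,\dots,\Lambda_k$. Write $f(\Lambda_j)=\Lambda_{\pi(j)}$. By the claim, each cycle of $\pi$ gives a quasi-attractor, which is proper. So the $\Lambda_j$ have small open neighborhoods $V_j$, with disjoint closures, such that $f(\overline{V_j})\subset V_{\pi(j)}$.

These inclusions persist for $g$ that is $C^1$-close to $f$. Each cycle then gives a trapping region of $g$, which contains a proper quasi-attractor $Q$. For each $j$ in the cycle, $Q\cap V_j$ is an unstable lamination, so it contains a minimal one. We have found $k$ minimal unstable laminations of $g$, each connected and contained in a proper quasi-attractor. By Proposition \ref{p.finite} there are no others. The same argument applies to $f^{-1}$, so $f\in\cO_a$.
\medskip

\noindent{\bf Second case: $f\in\cG\cap\cT$.}
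The only quasi-attractor is $M$, which is therefore $f$-minimal. By Theorem \ref{t.CP}(i) and connectedness, $\cW^u$ is minimal. So is $\cW^s$, by symmetry.

Suppose that $f$ has no center-contracting periodic point. The lamination $M$ is transverse, and it is not neutral because it contains a hyperbolic periodic point. By Proposition \ref{p.tricho} it has the SH property, and Corollary \ref{c.robust} gives $f\in\cO_m$. If $f$ has no center-expanding periodic point, we argue with $f^{-1}$.

If $f$ has periodic points of both types, we use Proposition \ref{p.cycle}. As the SH property is open \cite{PS}, we find elements of $\cG\cap\cT$, arbitrarily close to $f$, for which $M$ has this property. Their strong foliations are minimal, as we have just seen. By Corollary \ref{c.robust} they belong to $\cO_m$. \qed

\section{Breaking joint integrability}\label{s.break}

Here we prove Theorem \ref{t.NJI}. We work in a small $C^1$-open set $\cU_0$ where the constants of \S\ref{s.prelim} are uniform and where $L>1$ bounds the Lipschitz constants of $g^{\pm1}$. Let $d=\dim M$.

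A pair $(x,y)$, with $y\in\cW^s_{loc}(x)$ and $0<d(x,y)\le3r_0$, is \emph{$\eps$-integrable} if $\cW^s_{loc}(z)$ meets $\cW^u_{loc}(y)$ for every $z\in\cW^u_\eps(x)$, and if the same holds with $x$ and $y$ exchanged. Away from the diagonal, this condition is closed in $(x,y)$ and in the diffeomorphism.

\subsection{Three lemmas}

The first lemma says that $N$ backward iterates determine an unstable plaque up to an exponentially small error. Here and below, plaques are only compared away from their boundaries.

\begin{lema}\label{l.determine}
There are $C>0$ and $\theta<1$ with the following property. Let $g,g'\in\cU_0$ and $w\in\cW^u_{g',loc}(x')$. Assume that the first $N$ backward iterates of $x'$ and of $w$ are the same for $g$ and for $g'$. If $d(x,x')\le L^{-2N}$, then $d(w,\cW^u_{g,loc}(x))\le C\theta^N$.
\end{lema}

\begin{proof}
Take $w'\in\cW^u_{g,loc}(x)$ such that, in a chart, $w-w'$ belongs to $E^s\oplus E^c$. Let $\kappa_k=\prod_{i<k}\|Dg^{-1}|_{E^u(g^{-i}x')}\|\ge L^{-k}$. For $k\le N$, the images of $w,x',x,w'$ under $g^{-k}$ are within $C(1+\beta)^k\kappa_k$ of each other. Here $\beta$ is as small as we wish if $r_0$ and $\cU_0$ are small. The vector from $g^{-k}w$ to $g^{-k}w'$ stays in the center-stable cone. By domination, its length is at least $c(1-\beta)^k\lambda^{-k}\kappa_k\,d(w,w')$. Compare the two bounds for $k=N$.
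\end{proof}

Taking $g=g'$, we recover that unstable plaques depend on their base point in an $\alpha$-H\"older way, uniformly on $\cU_0$, for some $\alpha\in(0,1)$. The same holds for stable plaques.

\begin{lema}\label{l.avoid}
Let $f_0\in\cU_0$ and let $S$ be a local stable leaf of $f_0$. There is $\ell\ge1$ such that, for every small $\rho>0$, some open neighborhood $T$ of $S$ has the following property. If $f\in\cU_0$ and $D$ is a disk of radius $\rho$ and dimension $\dim E^u$ tangent to the unstable cone, then
\[
\{z\in D: f^k(z)\notin T\text{ for all }k\ge0\}
\]
is uncountable and contains, for each $n$, $2^n$ points at mutual distance at least $\rho L^{-\ell n}$.
\end{lema}

\begin{proof}
Choose $\ell$ so that $f^\ell(D)$ always contains $\ell+3$ disks of radius $\rho$ at mutual distance at least $\rho$. For small $\rho$, the disks $f^i(D)$ with $0\le i\le\ell$ are small and make a definite angle with $S$. So, if $T$ is thin enough, each set $f^{\ell-i}(T\cap f^iD)$ has diameter less than $\rho$ and meets at most one of the $\ell+3$ disks. Two disks avoid all these sets. Repeating the argument in each of them gives a binary tree of disks, whose branches provide the required points.
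\end{proof}

A point $x$ is \emph{escaping} for $f$ if the closure of $\{f^k(x):k\ge1\}$ is disjoint from $\cW^s_{loc}(x)$.

\begin{lema}\label{l.escape}
Escaping points are dense in every unstable leaf.
\end{lema}

\begin{proof}
Apply Lemma \ref{l.avoid} to $S=\cW^s_{loc}(x)$. For large $m$, the disk $D=f^{-m}(\cW^u_\rho(f^mx))$ is so small that $\cW^s_{loc}(z)\subset T$ for all $z\in D$. Uncountably many $z\in D$ satisfy $f^k(z)\notin T$ for all $k\ge m$. Such a point is escaping unless $f^k(z)\in\cW^s_{loc}(z)$ for some $1\le k<m$.

In that case the sequence $(f^{jk}z)_j$ converges at a uniform exponential rate. Two points with this property which are close enough therefore have forward orbits that remain close. This is impossible for distinct points of $D$. So there are only finitely many exceptions.
\end{proof}

\subsection{The random perturbation}

\begin{prop}\label{p.random}
Let $x_0$ be escaping for $f_0\in\cU_0$, let $y_0\in\cW^s_{2r_0}(x_0)\setminus\{x_0\}$, and let $\eps>0$ be small. There are a compact neighborhood $Z$ of $(x_0,y_0)$ and a $C^1$-neighborhood $\cU$ of $f_0$ with the following property. For each $f\in\cU$, there are volume-preserving diffeomorphisms $h$, arbitrarily $C^\infty$-close to the identity, such that $f\circ h$ has no $\eps$-integrable pair in $Z$.
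\end{prop}

\begin{proof}
\emph{Step 1: the support.} Apply Lemma \ref{l.avoid} to $S=\cW^s_{loc}(x_0)$. Take $\rho$ and $T$ so small that $d(f_0^kx_0,T)>3\rho$ for all $k\ge1$, and that $\overline T$ meets the unstable plaques of $x_0$ and $y_0$ only within distance $\eps/2$ of these points. Let $T'$ be an open neighborhood of $S$ with closure in $T$.

Take a small ball $B$ around $x_0$ such that the closure of its double $2B$ misses $\cW^u_{loc}(y_0)$ and has all its local stable leaves in $T'$. Choose $m$ such that $f_0^{-m}(\cW^u_{2\rho}(f_0^mx_0))\subset B$. The iterates $1,\dots,m$ of this disk miss $\overline T$. Choose $Z\subset T'\times T'$ and $\cU$ so that these finitely many relations between compact and open sets persist.

Fix $f\in\cU$ and put
\[
\Gamma=\{z\in\overline B:f^k(z)\notin T\text{ for all }k\ge1\}.
\]
Let $g$ be $C^1$-close to $f$ and $(x,y)\in Z$. Applying Lemma \ref{l.avoid} to a disk in $f^m(\cW^u_{g,loc}(x))$, we get for every $n\geq1$:
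\begin{equation}\label{e.points}
\Gamma\cap\cW^u_{g,loc}(x)\text{ contains $2^n$ points at mutual distance at least }e^{-Cn}.
\end{equation}

\emph{Step 2: the perturbations.} For large $n$, set
\[
s=e^{-n^2},\qquad\sigma=e^{-n^4},\qquad\eta=e^{-n^5},\qquad N=n^6 .
\]
Use a volume-preserving chart around $2B$, and let $e\in\RR^d$ span $E^c(x_0)$. Fix a smooth divergence-free field $Y$ on $\RR^d$, equal to $e$ on $[-2,2]^d$ and supported in $(-3,3)^d$.

Tile the chart by cubes of side $s$. A \emph{labeling} $\omega$ assigns to each cube an element of $(\ZZ/6\ZZ)^d\cup\{*\}$. We choose the labels independently and uniformly at random. Define
\[
Y_\omega(u)=\sum_vY(u/\sigma-v).
\]
The sum is over those $v\in\ZZ^d$ such that $\sigma v$ is within sup-distance $\sigma$ of $\Gamma$, and such that $v$ modulo $6$ is the label of the cube containing $\sigma v$. Let $h_\omega$ be the time-$\eta$ map of $Y_\omega$, and let $g_\omega=f\circ h_\omega$. Since $\eta\sigma^{-j}\to0$ for every $j$, the maps $h_\omega$ tend to the identity in the $C^\infty$-topology as $n\to\infty$. They are supported in the $C\sigma$-neighborhood of $\Gamma$. We note two properties.
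\begin{itemize}
\item[(a)] For $z\in\Gamma$, let $S_z=\cW^s_{f,loc}(z)$. Then $h_\omega^{-1}(S_z)$ lies in a stable leaf of $g_\omega$. Indeed $f^k(S_z)$ misses $2B$ for $k\ge1$, since otherwise $f^k(z)\in T$. So $g_\omega^k(h_\omega^{-1}S_z)=f^k(S_z)$ is tangent to the stable cone for all $k\geq1$.
\item[(b)] On $T'$ we have $g_\omega^{-k}=f^{-k}$ for $1\le k\le n^3$. Indeed $f^k$ sends the support of $h_\omega$ to within $C\sigma L^{n^3}$ of $M\setminus T$, hence outside $T'$.
\end{itemize}

\emph{Step 3: counting unstable plaques.} Partition $M$ into at most $e^{CN}$ sets of diameter at most $L^{-2N}$. For $x\in T'$, the \emph{type} of $(\omega,x)$ consists of:
\begin{itemize}
\item[--] the element of the partition containing $x$;
\item[--] for each $1\le k\le N$, the cubes within distance $3s$ of $g_\omega^{-k}(x)$, with their labels.
\end{itemize}
There are at most $e^{CN}(Cs^{-d})^{CN}\le e^{Cn^8}$ types.

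Suppose that $(\omega,x)$ and $(\omega',x')$ have the same type, and let $w\in T'\cap\cW^u_{g_{\omega'},loc}(x')$. The backward orbits of $w$ under $g_\omega$ and $g_{\omega'}$ agree up to time $n^3$, by (b). For $n^3<k\le N$, the point $g_{\omega'}^{-k}(w)$ is within $C\lambda^{n^3}<s$ of $g_{\omega'}^{-k}(x')$, so $h_\omega=h_{\omega'}$ near it. Hence the two orbits agree up to time $N$, and the same is true for $x'$. By Lemma \ref{l.determine}, with $\delta=C\theta^N$:
\begin{equation}\label{e.type}
\text{inside $T'$, unstable plaques of the same type are $\delta$-close.}
\end{equation}

\emph{Step 4: each type is unlikely.} A triple $(\omega,x,y)$ is \emph{bad} if $(x,y)\in Z$ is $\eps$-integrable for $g_\omega$. Its type is the pair formed by the types of $(\omega,x)$ and $(\omega,y)$. We write $P,Q$ for the unstable plaques of $g_\omega$ at $x,y$.

Fix a type and one bad triple of that type, with plaques $P_*,Q_*$. Choose $2^n$ points of $\Gamma\cap P_*$ as in \eqref{e.points}. For such a point $z$, consider the $3^d$ cubes equal or adjacent to the cube of $z$, and a lattice point $v_z$ nearest to $z/\sigma$. We say that $\omega$ is \emph{idle at $z$} if all these cubes have the label $*$, and \emph{active at $z$} if they all have the label $v_z$ modulo $6$. Each event has probability $c_0=(6^d+1)^{-3^d}$. In the first case $h_\omega^{-1}(z)=z$, and in the second $h_\omega^{-1}(z)=z-\eta e$.

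\begin{af}
The bad triples of the given type cannot include both one that is idle at $z$ and one that is active at $z$.
\end{af}

Take a bad triple that is idle at $z$. By \eqref{e.type}, some $z'\in P$ is $\delta$-close to $z$. By integrability, the stable plaque of $z'$ meets $Q$. By (a) and H\"older continuity, the intersection point is $C\delta^\alpha$-close to $h_\omega^{-1}(S_z)$, which coincides with $S_z$ near $Q$. Using \eqref{e.type} again, we get
\[
d(S_z,Q_*)\le C\delta^\alpha .
\]

Now take any bad triple of the given type. By this inequality and \eqref{e.type}, some point of its plaque $Q$ is $C\delta^\alpha$-close to $h_\omega^{-1}(S_z)$. The stable plaque of that point meets $P$. As before, we obtain
\[
d(h_\omega^{-1}(S_z),P_*)\le C\delta^{\alpha^2}\le Ce^{-cn^6}.
\]
All the points used here are close to $S_z$, so they lie in $T'$; this justifies the uses of \eqref{e.type} and of $\eps$-integrability.

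Suppose that this triple is active at $z$. Then $h_\omega^{-1}(S_z)$ passes through $z-\eta e$ and is tangent to the stable cone, while $P_*$ passes through $z$ and is tangent to the unstable cone. Their distance is therefore at least $c\eta=ce^{-n^5}$. This is a contradiction for large $n$, and the claim is proved.

So at each of the $2^n$ points, one event of probability $c_0$ is excluded for all labelings that occur in a bad triple of the given type. These events are independent, because $e^{-Cn}\gg s$. Summing over types, the probability that $\omega$ occurs in some bad triple is at most
\[
e^{Cn^8}(1-c_0)^{2^n}.
\]
This is less than $1$ for large $n$, so some $h_\omega$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{t.NJI}}

For small $a,\eps>0$, let $\cN(a,\eps)$ be the set of $g\in\cU_0\cap\cD$ with no $\eps$-integrable pair such that $a\le d(x,y)\le r_0$. This set is open. We show that it is dense near any $f_0\in\cU_0\cap\cD$.

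Let $(x,y)$ be such a pair for $f_0$. By Lemma \ref{l.escape}, there is an escaping point $x_0\in\cW^u(x)$ very close to $x$. Let $y_0\in\cW^u_{loc}(y)$ be its image by the stable holonomy, and let $Z$ be given by Proposition \ref{p.random} for $\eps/2$. If $g$ is close to $f_0$, any $\eps$-integrable pair of $g$ near $(x,y)$ can be slid along its unstable plaques to an $\eps/2$-integrable pair in $Z$.

By compactness we get finitely many sets $Z_i$ such that any $g$ near $f_0$ with no $\eps/2$-integrable pair in $\bigcup_i Z_i$ belongs to $\cN(a,\eps)$. For each $i$ this condition is open, and it is $C^r$-dense near $f_0$ by Proposition \ref{p.random}. So $\cN(a,\eps)$ is dense.

Finally, suppose that $f\in\cU_0$ is not strongly non-jointly integrable. By forward iteration and invariance of domain, it has an $\eps$-integrable pair at distance at most $r_0$, for some $\eps>0$. Hence the dense $G_\delta$ subset $\bigcap_{j\geq j_0}\cN(1/j,1/j)$ of $\cU_0\cap\cD$ consists of strongly non-jointly integrable diffeomorphisms. Countably many sets $\cU_0$ cover $\cD$, and the theorem follows. \qed

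\section{Neutral laminations}\label{s.neutral}

Here we prove Proposition \ref{p.neutral}. Assume that the basin of the lamination has empty interior. Let $K$ be given by Theorem \ref{t.CP}(iii), and let $F$ be an iterate of $f$ which preserves $K$. Then $K$ has no periodic point, and
\begin{equation}\label{e.neutral}
\|DF^n|_{E^c(x)}\|\asymp1\qquad\text{for all }x\in K,\ n\in\ZZ .
\end{equation}

\subsection{Reduction of the dimension}

The set $K$ meets each unstable leaf at most once. By \eqref{e.neutral}, the splitting $(E^s\oplus E^c)\oplus E^u$ over $K$ is $2$-normally hyperbolic. By \cite[Main Theorem and Corollary 1.5]{BC2}, $K$ therefore lies in the interior of a locally invariant $C^2$-submanifold $\Sigma$, tangent to $E^s\oplus E^c$ along $K$. Since $\Sigma$ is normally expanded, it contains the small stable plaques of the points of $K$. They are hypersurfaces of $\Sigma$.

Inside $\Sigma$, the plaque family theorem \cite[Theorem 5.5]{HPS} gives a locally invariant family of curves $\gamma_x$, $x\in K$, with $\gamma_x$ tangent to $E^c$ at $x$. They are uniformly $C^2$, because \eqref{e.neutral} implies that $E^s$ is $2$-dominated by $E^c$. We orient them like $E^c$.

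On a small ball centered at $x\in K$, define the \emph{height} $H(w)$ of a point $w\in K$ as the arclength coordinate of $\cW^s_{loc}(w)\cap\gamma_x$. Stable plaques do not cross, so changing the curve $\gamma_x$ preserves the order of heights.

It also changes differences of heights only by a bounded factor. Indeed, let $J,J'$ be arcs of two such curves joining the same two stable plaques, and let $l$ be the larger of their lengths. For $n\le C\log(1/l)$, the arcs $F^nJ$ and $F^nJ'$ have bounded curvature. By \eqref{e.neutral} and bounded distortion, their lengths stay comparable to $|J|$ and $|J'|$. At the end of this time their endpoints are $l^2$-close. Hence $|J|\asymp|J'|$.

\subsection{The Denjoy--Schwartz argument}

Take a small non-empty set $A$ which is open and closed in $K$, and a point $z\in A$ of maximal height. Fix a small $\delta<d(A,K\setminus A)/3$ and put $z_j=F^{-j}(z)$. Let $G_j$ be the longest open arc of $\gamma_{z_j}$ which starts at $z_j$ in the positive direction, has length at most $\delta$, and meets no plaque $\cW^s_\delta(w)$ with $w\in K$.

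By the choice of $z$, we have $|G_0|=\delta$. The union of the plaques $\cW^s_\delta(w)$ is forward invariant. Hence every $G_j$ is non-empty, and
\begin{equation}\label{e.gap}
F^{-1}(G_j)\subset G_{j+1}\quad\text{whenever }|G_{j+1}|<\delta .
\end{equation}

Cover $K$ by finitely many balls of radius much smaller than $\delta$, each with its height function $H$. Distinct $z_i,z_j$ in one ball have distinct heights. Otherwise the stable leaf of $z$ would be periodic, and $K$ would contain a periodic point.

If $H(z_i)>H(z_j)$, then $\cW^s_\delta(z_i)$ meets the positive side of $\gamma_{z_j}$, necessarily outside $G_j$. So $H(z_i)-H(z_j)\ge c|G_j|$. In each ball, the intervals $(H(z_j),H(z_j)+c|G_j|)$ are therefore disjoint, and $\sum_j|G_j|<\infty$.

By \eqref{e.gap}, there is $j$ such that $F^{-n}(G_j)\subset G_{j+n}$ for all $n\ge0$. These arcs lie in uniformly $C^2$ curves and have summable lengths. So $F^{-n}$ has bounded distortion on $G_j$, and
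\[
\|DF^{-n}|_{E^c(z_j)}\|\le C\,|G_{j+n}|/|G_j|\longrightarrow0 .
\]
This contradicts \eqref{e.neutral}. \qed

\section{Heterodimensional cycles}\label{s.cycle}

Here we prove Proposition \ref{p.cycle}. Let $p$ be a center-contracting and $q$ a center-expanding periodic point of $f$.

\subsection{Creating the cycle}

Minimality of the strong foliations gives $p\dashv q$, together with two properties which are $C^1$-open by transversality and compactness:
\begin{itemize}
\item[(P1)] every leaf of $\cW^u$ meets $W^s(p)$;
\item[(P2)] $\cW^s(q)$ meets both components of $W^u(q)\setminus\cW^u(q)$.
\end{itemize}
By invariance, they hold at all points of the two orbits. Theorem \ref{t.connect} and Lemma \ref{l.divfree} give $g\in\cD_+$, arbitrarily close to $f$, with a point $z\in\cW^u(p)\cap\cW^s(q)$. (We keep the names $p,q$ for the continuations.)

We can also make the ratio of the two center exponents irrational. Take volume-preserving $C^r$-coordinates $(x^s,x^c,x^u)$ at $p$, with axes tangent to the three bundles, in which the local unstable manifold is $\{x^s=0,\,x^c=0\}$. They are obtained from smooth coordinates by a shear. Let $H=\chi\,x^cx^s_1$, where $\chi$ is a bump function with small support, equal to $1$ near $p$. The field $(\partial_{x_1^s}H)\partial_{x^c}-(\partial_{x^c}H)\partial_{x_1^s}$ is divergence-free and vanishes on the local unstable manifold. Composing $g$ with its time-$t$ map leaves the orbit of $z$ unchanged and multiplies the center multiplier of $p$ by $e^t$.

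We will show that $M$ has the SH property for $g$. Passing to an iterate, we assume that $p,q$ are fixed, with center multipliers $0<a<1<b$ and $\log a/\log b$ irrational. By Lemma \ref{l.select}, it suffices to derive a contradiction from an unstable disk $D$ such that
\begin{equation}\label{e.bounded}
S_n\phi\le C\quad\text{on $D$, for all }n\ge0 .
\end{equation}

\subsection{Linearizing coordinates}

For a center arc $J\subset W^u_{loc}(q)$, H\"older continuity of $\phi$ shows that $b^k|g^{-k}J|$ converges to a number comparable to $|J|$. Use the exponential chart at $q$, and let $e$ be the positive unit vector of $E^c(q)$. For $v\in W^u_{loc}(q)$, define $\zeta(v)$ by
\[
\lim_{k\to\infty}b^kg^{-k}(v)=\zeta(v)\,e .
\]
The limit exists on center arcs through $q$. By domination it depends only on the strong unstable plaque of $v$, so it exists everywhere. Along any positively oriented center arc $J$, the function $\zeta$ increases by $\lim b^k|g^{-k}J|$. Hence its level sets are the strong unstable plaques.

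In the same way we get a function $\xi$ on $W^s_{loc}(p)$. It vanishes at $p$, is constant on strong stable plaques, and increases by $\lim a^{-k}|g^kJ|\asymp|J|$ along positively oriented center arcs $J$.

By H\"older continuity again, there is $A>0$ such that
\begin{equation}\label{e.A}
a^{-i}b^{-j}\,\|Dg^{i+j}|_{E^c(g^{-i}z)}\|\longrightarrow A\qquad\text{as }i,j\to\infty ,
\end{equation}
and the left-hand side is $\asymp1$ for all $i,j\geq0$.

\subsection{Following the cycle}

Fix a small $\rho>0$ such that $E^c$ is uniformly contracted on $B_{2\rho}(p)$ and uniformly expanded on $B_{2\rho}(q)$. We may assume that the backward orbit of $z$ lies in $B_\rho(p)$. By (P1), after replacing $D$ by an iterate, we have $D\supset\cW^u_1(y)$ for some $y\in W^s_{loc}(p)$ with $d(y,p)\ll\rho$.

For large $n$, apply the intermediate value theorem to $\Delta(y,\cdot)$ along a center arc through $g^{-n}(z)$. We get a center arc $J_n$, possibly trivial, of length less than $\rho$. It goes from $g^{-n}(z)$ to a point whose stable plaque meets $\cW^u_{loc}(y)$, at a point $y_n$. Any limit $J$ of the $J_n$ is a center arc from $p$ to the stable plaque of $y$. In particular $|J|\asymp|\xi(y)|$.

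Suppose that $m\geq0$ satisfies $|g^kJ_n|\le\rho$ for $0\le k<n+m$. Then $|g^kJ_n|\le C(\theta^k+\theta^{n+m-k})$ for some $\theta<1$. So there is $\vartheta<1$ such that, for $0\le k\le\min\{n,m\}$,
\begin{equation}\label{e.dist}
|g^{n+m-k}J_n|=e^{O(\vartheta^k)}\,\|Dg^{n+m-2k}|_{E^c(g^{k-n}z)}\|\;|g^kJ_n| .
\end{equation}
The same distortion bound and \eqref{e.A} give
\begin{equation}\label{e.size}
|g^{n+m}J_n|\asymp a^nb^m|J_n|,\qquad \exp S_{n+m}\phi(y_n)\asymp a^nb^m .
\end{equation}
By induction on $m$, there is $c_1>0$ such that the supposition holds whenever $a^nb^m|J_n|\le c_1$.

If $\xi(y)=0$, then $|J_n|\to0$. We can choose $m=m(n)$ with $a^nb^m\to\infty$ and $a^nb^m|J_n|\le c_1$. Then \eqref{e.size} contradicts \eqref{e.bounded}.

Assume now that $\xi(y)\ne0$. By (P2) and backward iteration, there is $u\in\cW^s(q)\cap W^u_{loc}(q)$ such that
\[
\kappa=\frac{\zeta(u)}{A\,\xi(y)}
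\]
is positive and as small as we wish. By irrationality, we can choose $n,m\to\infty$ with $a^nb^m\to\kappa$. As $\kappa$ is small, \eqref{e.dist} and \eqref{e.size} apply. Along a subsequence, $J_n\to J$ and $g^{n+m}J_n\to J'$, where $J'$ is a center arc from $q$ to a point $v$. For fixed $k$, \eqref{e.A} and \eqref{e.dist} give
\[
b^k|g^{-k}J'|=e^{O(\vartheta^k)}A\kappa\;a^{-k}|g^kJ| .
\]
Let $k\to\infty$. As the orientation is preserved, we get $\zeta(v)=A\kappa\,\xi(y)=\zeta(u)$. So $u$ lies in the unstable plaque of $v$.

Since $g^{n+m}(y_n)\to v$, the point $u$ is a limit of points $u_n\in\cW^u_{loc}(g^{n+m}y_n)$. The preimages $w_n=g^{-n-m}(u_n)$ lie in $D$, and $S_{n+m}\phi(w_n)$ is bounded by \eqref{e.size}. By \eqref{e.bounded},
\[
S_k\phi(u_n)=S_{n+m+k}\phi(w_n)-S_{n+m}\phi(w_n)\le C
\]
for all $k\geq0$. In the limit, $S_k\phi(u)\le C$ for all $k$. But $u\in\cW^s(q)$, so $S_k\phi(u)\to+\infty$. This contradiction proves Proposition \ref{p.cycle}. \qed

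\begin{thebibliography}{KKO}

\bibitem[ABC]{ABC} F. Abdenur, C. Bonatti, S. Crovisier, Non-uniform hyperbolicity for $C^1$-generic diffeomorphisms. \emph{Israel J. Math.} {\bf 183} (2011), 1--60.

\bibitem[ACW]{ACW} A. Avila, S. Crovisier, A. Wilkinson, Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms. ArXiv:2504.01085.

\bibitem[BC$_1$]{BC1} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e. \emph{Invent. Math.} {\bf 158} (2004), 33--104.

\bibitem[BC$_2$]{BC2} C. Bonatti, S. Crovisier, Center manifolds for partially hyperbolic sets without strong unstable connections. \emph{J. Inst. Math. Jussieu} {\bf 15} (2016), 785--828. ArXiv:1401.2452.

\bibitem[CP]{CP} S. Crovisier, R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms. ArXiv:2607.04496.

\bibitem[CPS]{CPS} S. Crovisier, R. Potrie, M. Sambarino, Finiteness of partially hyperbolic attractors with one-dimensional center. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 53} (2020), 559--588.

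\bibitem[GS]{GS} S. Gan, Y. Shi, $C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle. ArXiv:2004.06855.

\bibitem[Go]{Go} N. Gourmelon, Adapted metrics for dominated splittings. \emph{Ergodic Theory Dynam. Systems} {\bf 27} (2007), 1839--1849.

\bibitem[HHU]{HHU} F. Rodriguez Hertz, J. Rodriguez Hertz, R. Ures, Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle. \emph{Invent. Math.} {\bf 172} (2008), 353--381.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}. Lecture Notes in Math. {\bf 583}, Springer (1977).

\bibitem[KKO]{KKO} V. Kleptsyn, Yu. Kudryashov, A. Okunev, Classification of generic semigroup actions of circle diffeomorphisms. ArXiv:1804.00951.

\bibitem[LT]{LT} D. Li, D. Turaev, Persistence of heterodimensional cycles. \emph{Invent. Math.} {\bf 236} (2024), 1413--1504.

\bibitem[MY]{MY} C. G. Moreira, J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.} {\bf 154} (2001), 45--96.

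\bibitem[PS]{PS} E. Pujals, M. Sambarino, A sufficient condition for robustly minimal foliations. \emph{Ergodic Theory Dynam. Systems} {\bf 26} (2006), 281--289.

\bibitem[R]{R} C. Robinson, Generic properties of conservative systems. \emph{Amer. J. Math.} {\bf 92} (1970), 562--603.

\bibitem[Sc]{Sc} A. J. Schwartz, A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds. \emph{Amer. J. Math.} {\bf 85} (1963), 453--458.

\bibitem[SW]{SW} Y. Shi, X. Wang, $C^r$-chain closing lemma for certain partially hyperbolic diffeomorphisms. ArXiv:2210.15896.

\bibitem[Y]{Y} J. Yang, Entropy along expanding foliations. \emph{Adv. Math.} {\bf 389} (2021), 107893.

\end{thebibliography}
\end{document}
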